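# Positive holomorphic sectional curvature does not imply rationality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth projective sixfold that carries a Kähler metric of positive holomorphic sectional curvature and is not stably rational. The metric is glued from Kähler quotients for different tori, using the Burns–Guillemin description of reduction as a Legendre transform. We also give rational manifolds of every dimension at least three that carry no such metric.

## 1. Introduction

Write HSC > 0 for positivity of the holomorphic sectional curvature of a Kähler metric. Hitchin [Hi] proved that a compact Kähler surface with HSC > 0 is rational. Yau asked whether this condition can be used to characterize rationality in higher dimensions ([Y1] and [Y2, Problem 67]; see the account in [Zh, §1]). The best known results are the following.

- A compact Kähler manifold with HSC > 0 is projective and rationally connected (Heier–Wong [HW] in the projective case, Yang [Ya] in general).
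- Such metrics exist on flag manifolds, where every invariant Kähler metric works (Li–Petersen [LP]). They also exist on projectivized vector bundles over manifolds with HSC > 0 (Alvarez–Heier–Zheng [AHZ]).
- Zhang [Zh] proved that they exist on compact Kähler quotients of flat space, and on iterated point blow-ups of projective toric manifolds. Hence a surface is rational if and only if it admits a metric with HSC > 0.

Zhang points out that the position of HSC > 0 in the chain

$$\text{rational}\Rightarrow\text{stably rational}\Rightarrow\text{unirational}\Rightarrow\text{rationally connected}$$

is unknown. To my knowledge, no irrational example was known in any dimension. Our main result provides one.

**Theorem A.** *For every $n\ge 6$ there is a smooth projective $n$-fold $X$ that has a Kähler metric with HSC > 0 and is not stably rational. It is unirational, and $H^3(X,\mathbb Z)$ has an element of order two.*

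Because of this torsion, $X$ is not even homotopy equivalent to a stably rational projective manifold. The converse implication also fails.

**Theorem B.** *For every $n\ge3$ there is a smooth rational projective $n$-fold on which every Kähler metric has negative total scalar curvature. In particular, it has no Kähler metric with HSC ≥ 0.*

Sha and Wang [SW] recently constructed uniruled projective manifolds with no Kähler metric of nonnegative scalar curvature, so the phenomenon in Theorem B is theirs. Yau's question requires rational examples. I have not determined whether theirs are rational, so §6 gives a short independent construction.

Thus HSC > 0 is neither sufficient nor necessary for rationality. We do not settle the questions in Problem 67 on unirationality and on blow-ups.

**Method.** Burns and Guillemin [BG, §§4–5] express the potential of a Kähler quotient as a partial Legendre transform of the potential upstairs. In toric terms, each coordinate of the flat space being reduced contributes a term $\lambda\log\lambda$, with $\lambda$ affine, to the Legendre-dual potential.

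We add redundant terms of this kind. They keep HSC > 0 and make the metric a thin cone near chosen fixed points. A partial Legendre transform shows that these cones have a nonabelian symmetry group. We can therefore change tori near each fixed point and resolve a quotient singularity that is not toric for the original torus.

Monotonicity of holomorphic sectional curvature under reduction goes back to Kobayashi [Kb]. Lemma 2(a) below is a form of Zhang's toric theorem.

## 2. A linear test for positive curvature

We use standard toric geometry [CLS]. Let $N$ be a lattice of rank $n\geq2$ with dual $M$, and regard elements of $N_{\mathbb R}$ as linear functions on $M_{\mathbb R}$. Put $T=N\otimes\mathbb C^*$, and define $\operatorname{Log}:T\to N_{\mathbb R}$ by $\langle m,\operatorname{Log}t\rangle=\log|t^m|^2$.

Let $P\subset M_{\mathbb R}$ be an $n$-dimensional polyhedron with rational facet normals and at least one vertex, and let $X_P$ be its toric variety. For each facet $F$, let $\lambda_F$ be the affine function that is nonnegative on $P$, vanishes on $F$, and has primitive linear part.

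We mark some vertices, possibly none. Let $X_P^\circ$ be the complement of the corresponding fixed points, and assume that it is smooth. For each marked vertex $p$, fix an affine function $\ell_p$ that vanishes at $p$ and is positive on $P\setminus\{p\}$.

Put $\eta(s)=s\log s$. A *potential* is a function

$$u=\sum_F\eta(\lambda_F)+L\sum_p\eta(\ell_p)+w,$$

where $L\ge0$ and $w$ is smooth up to the boundary of $P$. If $P$ is unbounded, we also require $u(\mu)/|\mu|\to\infty$.

At interior points of $P$, for $W\in M_{\mathbb C}$ and $y\in M_{\mathbb R}$, define

$$Q_u=D^4u(W,W,\bar W,\bar W)+4D^3u(W,\bar W,y)+2D^2u(y,y),\qquad E=|W|^4+|y|^2 .$$

Inequalities between such expressions are meant for all $W$ and $y$. The letters $c$ and $C$ denote positive constants.

The expression $Q_u$ is linear in $u$ and vanishes for affine $u$. For smooth $w$ we have $|Q_w|\le C\|w\|_{C^4}E$. For a positive affine function $\lambda$,

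$$Q_{\eta(\lambda)}=\frac{2q_\lambda^2}{\lambda},\qquad q_\lambda=\frac{|d\lambda(W)|^2}{\lambda}-d\lambda(y).\tag{1}$$

In particular, $|q_\lambda|\le CQ_{\eta(\lambda)}^{1/2}$ wherever $\lambda$ is bounded.

Put $Q_P=\sum_FQ_{\eta(\lambda_F)}$. Call a potential $u$ *positive* if every point of $P$ other than a marked vertex has a neighbourhood on which

$$Q_u\ge c\,(Q_P+E).\tag{2}$$

**Proposition 1.** *Let $u$ be a positive potential, and put*

$$\phi(t)=\max_{\mu\in P}\big(\langle\mu,\operatorname{Log}t\rangle-u(\mu)\big).$$

*Then $\omega_u=i\partial\bar\partial\phi$ extends from $T$ to a Kähler metric on $X_P^\circ$ with HSC > 0.*

*Proof.* Taking $W=0$ in (2) shows that $u$, and its restriction to each face of positive dimension, has positive definite Hessian. These functions are superlinear and have inward slope $-\infty$ at their boundaries. Their gradient maps are therefore diffeomorphisms onto the dual vector spaces. In particular $\omega_u$ is Kähler on $T$.

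*Extension.* This is the usual argument [Gu, Ab]. Consider a face other than a marked vertex. Near its relative interior, choose affine lattice coordinates in which it is $\mu_1=\dots=\mu_k=0$ and $u=\sum_{i\le k}\eta(\mu_i)+w$, with $w$ smooth. In the chart $\mathbb C^k\times(\mathbb C^*)^{n-k}$, the equation $\operatorname{Log}t=\nabla u$ reads

$$|t_i|^2=\mu_ie^{1+\partial_iw}\quad(i\le k),\qquad |t_j|^2=e^{\partial_jw}\quad(j>k).$$

The map $\mu\mapsto(|t_i|^2)$ is a local diffeomorphism up to the face, and it maps the open face onto $\{0\}\times\mathbb R_{>0}^{n-k}$. So $\mu$ is a smooth function of $t$ near the corresponding orbit, and so is the local Kähler potential $\sum_{i\le k}\mu_i+\mu\cdot\nabla w-w$.

Along the orbit the Levi form is block diagonal. One block is $\operatorname{diag}(e^{-1-\partial_iw})$. The other, in logarithmic coordinates, is the inverse Hessian of $u$ on the face. Both are positive.

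*Curvature.* In the coordinates $\zeta=\log t$, write $\phi=f(x)$ with $x=\zeta+\bar\zeta$. Put $\mu=\nabla f$ and $B=D^2u$, extended complex bilinearly. Subscripts denote derivatives in $x$. For a $(1,0)$-vector $V$, put $W=\mu_V$. Then $|V|^2=B(W,\bar W)$, and the Kähler curvature formula is

$$R(V,\bar V,V,\bar V)=-f_{VV\bar V\bar V}+B(\mu_{VV},\mu_{\bar V\bar V}).$$

Differentiating $\nabla u(\mu(x))=x$ gives $B(\mu_a,\cdot)=a$, then $B(\mu_{ab},\cdot)=-D^3u(\mu_a,\mu_b,\cdot)$, and then

$$f_{abcd}=-D^4u(\mu_a,\mu_b,\mu_c,\mu_d)+B(\mu_{ab},\mu_{cd})+B(\mu_{ac},\mu_{bd})+B(\mu_{ad},\mu_{bc}).$$

With the real vector $y=\mu_{V\bar V}$, we obtain

$$R(V,\bar V,V,\bar V)=D^4u(W,W,\bar W,\bar W)-2B(y,y)=Q_u(W,y).$$

Where (2) holds, (1) gives

$$\frac{|d\lambda_F(W)|^2}{\lambda_F}=q_{\lambda_F}+d\lambda_F(y)\le CQ_u^{1/2}.$$

Also $|W|^2\le CQ_u^{1/2}$, so $B(W,\bar W)\le CQ_u^{1/2}$. Thus near each point of $X_P^\circ$, the holomorphic sectional curvature on $T$ has a positive lower bound. The bound extends by continuity. ∎

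**Lemma 2.**

(a) *If $P$ is compact, then $Q_P\ge cE$.*

(b) *Let $P$ be a cone with vertex $0$. Let $v=\sum\theta_F\lambda_F$ with all $\theta_F>0$, and put $U=\eta(v)+\eta(v+1)$. On every bounded subset of $P$,*

$$|dv(W)|^4+dv(y)^2\le CQ_U,\qquad E\le C(Q_P+Q_U).$$

*Proof.* For any combination $v=\sum\theta_F\lambda_F$ we have

$$\sum_F\theta_F\frac{|d\lambda_F(W)|^2}{\lambda_F}=\sum_F\theta_Fq_{\lambda_F}+dv(y).$$

Suppose that all $\theta_F>0$, and work on a bounded set. Then each $|d\lambda_F(W)|^2/\lambda_F$ is at most $C(Q_P^{1/2}+|dv(y)|)$. By (1), the same bound holds for $|d\lambda_F(y)|$. Since the $d\lambda_F$ span $N_{\mathbb R}$,

$$E\le C\big(Q_P+dv(y)^2\big).\tag{3}$$

If $P$ is compact, we can choose $\theta_F>0$ so that $v$ is constant. This proves (a).

For (b), observe that

$$q_v-q_{v+1}=\frac{|dv(W)|^2}{v(v+1)}.$$

Hence $|dv(W)|^2/v\le CQ_U^{1/2}$, and then $|dv(y)|\le CQ_U^{1/2}$ by (1). Now apply (3). ∎

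## 3. Changing the torus on a cone

Call a cone $\sigma\subset N_{\mathbb R}$ *round* if it has generators $n_{ji}$, with $1\le j\le s$ and $0\le i\le k_j$, where $k_j\geq1$, and there are $v\in N$ and positive integers $d_j$ such that:

- $\sum_i n_{ji}=d_jv$ for each $j$;
- $v$ and the $n_{ji}$ with $i\ge1$ form a basis of $N$.

The generators with a fixed $j$ form a *block*.

The dual cone $\sigma^\vee$ is the cone over a product of simplices. The proper faces of $\sigma$ are obtained by omitting at least one generator from each block, and they are smooth. The affine toric variety $X_\sigma$ is the cone over $\prod\mathbb P^{k_j}$ polarized by $\mathcal O(d_1,\dots,d_s)$. It is smooth away from its vertex $o$.

In Cox's presentation, $X_\sigma$ is the quotient of $\bigoplus_j\mathbb C^{k_j+1}$ by the kernel of the homomorphism from the diagonal torus to $T$ defined by the $n_{ji}$. Written in the above basis, this kernel is

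$$\Big\{(a_1I,\dots,a_sI):\prod a_j^{d_j}=1\Big\}.$$

It commutes with $\mathcal K=\prod U(k_j+1)$, so $\mathcal K$ acts on $X_\sigma$.

Mark the vertex of $\sigma^\vee$. For $L\ge1$ put

$$u_L=\sum_{j,i}\eta(n_{ji})+LU,\qquad U=\eta(v)+\eta(v+1).$$

By Lemma 2(b), $u_L$ satisfies (2) on every bounded set. Let $\omega_L$ be the resulting metric on $X_\sigma\setminus\{o\}$, and let $r$ be the composition of $v$ with the moment map $\mu$ of $\omega_L$.

**Lemma 3.** *The metric $\omega_L$ and the function $r$ are $\mathcal K$-invariant. Moreover, $r$ extends to a proper continuous function on $X_\sigma$ that vanishes only at $o$.*

*Proof.* If $t\in T$ has Cox coordinates $z_{ji}$, then $\operatorname{Log}t=\sum n_{ji}\log|z_{ji}|^2$. We perform the Legendre transform in two steps, first keeping $v(\mu)=r$ fixed. For $b_i>0$,

$$\max_{a_i\ge0,\ \sum a_i=a}\ \sum_i\big(a_i\log b_i-\eta(a_i)\big)=a\log\sum_i b_i-\eta(a).$$

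Applying this to each block gives

$$\phi=\max_{r\ge0}\Big(r\rho-\sum_j\eta(d_jr)-L\eta(r)-L\eta(r+1)\Big),\qquad \rho=\sum_jd_j\log\sum_i|z_{ji}|^2 .$$

Thus $\phi$ and the maximizer $r$ are functions of $\rho$, and $r$ increases from $0$ to $\infty$ with $\rho$. Finally, $e^\rho$ is a $\mathcal K$-invariant squared norm on the cone $X_\sigma$. ∎

Call an automorphism of $T$ *affine* if it has the form $t\mapsto t_0A(t)$, where $A\in GL(N)$ and $t_0$ lies in the compact torus.

**Lemma 4.** *Let $g\neq1$ be an affine automorphism of finite order whose linear part permutes the generators within each block of $\sigma$. Suppose that $\langle g\rangle$ acts freely on $X_\sigma\setminus\{o\}$. Then $X_\sigma/\langle g\rangle$ has a resolution, isomorphic to it away from the vertex, with the following property. For all large $L$, the resolution has a Kähler metric with HSC > 0 that equals $\omega_L$ on $\{r>2\}$.*

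*Proof.* The automorphism $g$ lifts to a permutation of the Cox coordinates within blocks, followed by a unitary diagonal matrix. This lift lies in $\mathcal K$, so it is conjugate in $\mathcal K$ to a diagonal matrix. By Lemma 3 we may therefore assume that $g$ is an element of the compact torus.

The quotient is now toric, with the same cone $\sigma$ and a larger lattice. Since the action is free away from $o$, the quotient has an isolated singularity and the $n_{ji}$ remain primitive.

Resolve it by torus-equivariant blow-ups with centres over the vertex. The result has a relatively ample exceptional divisor, so it is the toric variety of a polyhedron

$$\hat P=\sigma^\vee\cap\{\lambda_1\ge0,\dots,\lambda_m\ge0\}.$$

Here the $\lambda_k$ define the new facets. They are negative at $0$, and their linear parts lie in the interior of $\sigma$. After scaling $\hat P$, we may assume that all $\lambda_k$ are positive on $\sigma^\vee\cap\{v\ge1/2\}$.

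Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. On $\hat P$, with no marked vertices, consider the potential

$$\hat u=u_L+\chi(v)h,\qquad h=\sum_k\eta(\lambda_k).$$

Where $v\le1$, we have $Q_{\hat u}=Q_{\hat P}+LQ_U$, so (2) follows from Lemma 2(b).

Where $v\ge1$, the function $h$ is smooth, so locally $0\le Q_h\le CE$. It is therefore enough to show there that $Q_{\hat u}\ge c(Q_{\sigma^\vee}+E)$ locally. For $v\ge2$ this holds because $\hat u=u_L$.

On $\{1\le v\le2\}$, expand $Q_{\chi(v)h}$ by the Leibniz rule. Each term in which $\chi$ is differentiated contains $dv(W)$, $dv(\bar W)$ or $dv(y)$. Young's inequality and Lemma 2(b) give, for every $\delta>0$,

$$\big|Q_{\chi(v)h}-\chi(v)Q_h\big|\le C\big(|dv(W)|E^{3/4}+|dv(y)|E^{1/2}\big)\le\delta E+C_\delta Q_U .$$

The constants do not depend on $L$. Choose $\delta$ so that $\delta E\le\frac12(Q_{\sigma^\vee}+Q_U)$. For $L\ge C_\delta+1$ we then have

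$$Q_{\hat u}\ge\tfrac12(Q_{\sigma^\vee}+Q_U)\geq c(Q_{\sigma^\vee}+E).$$

Thus $\hat u$ is positive. It equals $u_L$ on $\{v>2\}$, so Proposition 1 finishes the proof. ∎

## 4. Resolving quotients of toric varieties

**Theorem 5.** *Let a finite group $G$ of affine automorphisms of $T$ act on a projective toric variety $Y$. Suppose that every point with nontrivial stabilizer is a torus-fixed point with a round cone, and that its stabilizer is cyclic and preserves each block. Then $Y/G$ has a projective resolution carrying a Kähler metric with HSC > 0.*

*Proof.* Mark the points with nontrivial stabilizer. Their affine charts are smooth away from the vertices. Apply functorial resolution [Ko, Chapter 3] to the complement of the marked points. This is projective, is equivariant for $T$ and $G$, and leaves those charts unchanged. So we may assume that $Y$ is smooth, with free $G$-action, away from the marked points.

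Write $Y=X_P$. Replacing $P$ by the Minkowski sum of its images, we may assume that it is invariant under the linear action of $G$ on $M_{\mathbb R}$.

Choose the round structures on the marked cones $\sigma_p$ equivariantly, and put $\ell_p(\mu)=v_p(\mu-p)$. Fix $L$ so large that Lemma 4 applies at every marked point. For $0<\varepsilon\le1$ let

$$u^\varepsilon=\sum_F\eta(\lambda_F)+L\sum_p\big(\eta(\ell_p)+\eta(\ell_p+\varepsilon)\big).$$

By (1), $Q_{u^\varepsilon}\ge Q_P$. So $u^\varepsilon$ is positive by Lemma 2(a).

For a marked vertex $p$, let $w_p$ be the sum of the terms of $u^\varepsilon$ that involve neither $\ell_p$ nor a facet through $p$. It is smooth on a fixed neighbourhood of $p$, with derivative bounds independent of $\varepsilon$. Let $R_p$ be $w_p$ minus its first-order Taylor polynomial at $p$.

For small $\varepsilon$, the sets $P\cap\{\ell_p\le7\varepsilon\}$ are disjoint and lie in these neighbourhoods, and on each of them $P$ coincides with $p+\sigma_p^\vee$. Define the $G$-invariant potential

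$$u=u^\varepsilon-\sum_p\chi\Big(\frac{\ell_p}{3\varepsilon}\Big)R_p .$$

We have $\eta(\varepsilon s)=\varepsilon\eta(s)+s\varepsilon\log\varepsilon$. So on $\sigma_p^\vee\cap\{v_p\le7\}$,

$$\varepsilon^{-1}u(p+\varepsilon\xi)=u_L(\xi)+a(\xi)+b+\big(1-\chi(v_p(\xi)/3)\big)\,\varepsilon^{-1}R_p(p+\varepsilon\xi),\tag{4}$$

for some $a\in N_{\mathbb R}$ and $b\in\mathbb R$.

The last term is $O(\varepsilon)$ in $C^4$, so it changes $Q$ by at most $C\varepsilon E$. The potential $u_L$ satisfies (2) uniformly on this set, so the right side of (4) does too when $\varepsilon$ is small. Positivity is unaffected by the rescaling, because the left side has $Q$ equal to $\varepsilon^{-1}Q_u(\varepsilon W,\varepsilon y)$. Where all $\ell_p\geq6\varepsilon$, we have $u=u^\varepsilon$.

Thus $u$ is positive, and $\omega_u$ is a $G$-invariant metric with HSC > 0 on $X_P^\circ$.

On $\{v_p<3\}$ the last term of (4) vanishes. It follows that $a$ is fixed by the stabilizer $G_p$. Let $\tau\in T$ be the positive real element with $\operatorname{Log}\tau=a$. Translation by $\tau$ commutes with $G_p$. By (4), it identifies

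$$\big(\{0<r<3\},\ \varepsilon\omega_L\big)$$

holomorphically and isometrically with a punctured neighbourhood of the marked point in $(X_P^\circ,\omega_u)$.

At the image in $Y/G$ of each marked point, replace $\{r<3\}/G_p$ by its resolution from Lemma 4, with the metric multiplied by $\varepsilon$. The metrics agree on $\{2<r<3\}$. We obtain a compact Kähler manifold with HSC > 0 that is a modification of $Y/G$. Being Kähler and Moishezon, it is projective. ∎

## 5. Proof of Theorem A

Let $\Gamma=\mathbb F_2^4$, with coordinate functions $\alpha_1,\alpha_2,\beta_1,\beta_2$. Put $\alpha_3=\alpha_1+\alpha_2$ and $\beta_3=\beta_1+\beta_2$. With indices taken modulo 3, let $\Gamma$ act on $(\mathbb P^1)^6$ by

$$t_k\mapsto(-1)^{\beta_{k+1}}\,t_k^{(-1)^{\beta_k}},\qquad w_k\mapsto(-1)^{\alpha_k}\,w_k^{(-1)^{\beta_k}}\qquad(k=1,2,3).$$

The action is faithful. On each factor it is through the Klein group $\{\pm z^{\pm1}\}$. The action on the $t_k$ complexifies the one that defines the flat Hantzsche–Wendt manifold.

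**Proposition 6.** *The variety $(\mathbb P^1)^6/\Gamma$ is birational to a projective manifold $X$ with HSC > 0.*

*Proof.* **The torus.** The subgroup $\{\beta_1=\beta_2=0\}$ changes the signs of an even number of the $w_k$. Let $T$ be the quotient of $(\mathbb C^*)^6$ by this subgroup. Let $f_k$ be the cocharacter dual to $t_k$, and let $e_k$ be half the cocharacter dual to $w_k$. Then

$$N=\bigoplus_k\mathbb Zf_k\ \oplus\ \Big\{\sum_k b_ke_k:\ b_k\in\mathbb Z,\ \sum_k b_k\text{ even}\Big\}.$$

The group $G=\{\alpha_1=\alpha_2=0\}=\{1,g_1,g_2,g_3\}$ acts on $T$ by affine automorphisms, and $T/G$ is birational to $(\mathbb P^1)^6/\Gamma$.

Number its elements so that $\beta_k(g_k)=0$. Then $g_k$ sends $t_k$ to $-t_k$ and fixes $w_k$. Its linear part fixes $f_k$ and $e_k$, and negates $f_j$ and $e_j$ for $j\ne k$.

**The polytope.** Let $P_0$ be the $G$-invariant polytope

$$|f_k-e_k|\le1\quad(k=1,2,3),\qquad |e_1|+|e_2|\le1,\qquad |e_1|+|e_3|\le2 .$$

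For $k=1,2,3$, put $h_k=1,1,2$ and $(k',k'')=(2,3),(1,3),(1,2)$, respectively. For signs $a,b\in\{\pm1\}$, define the point $p=p(k,a,b)$ by

$$f_k-e_k=-a,\qquad e_k=-bh_k,\qquad f_j=e_j=0\quad(j\ne k).$$

Each of these twelve points lies on exactly three facets of $P_0$. Their primitive inward normals are

$$n_0=2a(f_k-e_k),\qquad n_\pm=be_k\pm e_{k'} .$$

Put

$$v=af_k+(b-a)e_k,\qquad m_1=f_{k'},\qquad m_2=f_{k''},\qquad m_3=e_{k'}+be_{k''} .$$

Then $n_0+n_++n_-=2v$, and $v,n_+,n_-,m_1,m_2,m_3$ is a basis of $N$.

The element $g_k$ fixes $p$, $v$ and $n_0$, exchanges $n_+$ and $n_-$, and negates each $m_i$. The other two involutions send $p$ to $p(k,-a,-b)$. They carry $v$ and the pairs $\{\pm m_i\}$ to those attached to that point.

None of the other eleven points $q$ lies on all three facets through $p$, so $v(q-p)>0$. Choose a large integer $d$, and let $P\subset P_0$ be cut out by the further inequalities

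$$(dv\pm m_i)(\mu-p)\ge0\qquad(i=1,2,3)$$

for all twelve points $p$. For large $d$, the inequalities attached to $p$ are strict at every other $q$.

So $P$ is a $G$-invariant polytope with a vertex at each $p$. The normal cone $\sigma_p$ is round, with blocks

$$\{n_0,n_+,n_-\},\qquad\{dv+m_i,\ dv-m_i\}\quad(i=1,2,3).$$

The stabilizer of $p$ is $\langle g_k\rangle$, and it preserves each block.

**The fixed points.** Suppose that $g_k$ fixes a point of $X_P$ in the orbit belonging to a cone $\sigma$. Then $\sigma$ is $g_k$-invariant. So its relative interior contains a vector of the fixed plane $\mathbb Rf_k+\mathbb Re_k$.

This plane is covered by the four cones spanned by $a(f_k-e_k)$ and $be_k$, and each of them lies in $\sigma_{p(k,a,b)}$. Hence $\sigma$ is a face of one of these $\sigma_p$.

A proper face of $\sigma_p$ omits a generator from each block. So the only invariant proper faces are

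$$\{0\},\qquad \operatorname{cone}(n_+,n_-),\qquad \operatorname{cone}(n_0).$$

The character $t_k$ is a unit on the first two orbits, and $t_kw_k^2$ is a unit on the third. Both characters change sign under $g_k$, so $g_k$ has no fixed point in these orbits.

Only the twelve torus-fixed points above have nontrivial stabilizers, and Theorem 5 applies. ∎

The next argument follows the method of Saltman [Sa] and Bogomolov [Bo]. See [KT] for a general treatment of Brauer groups of finite quotients, and [CS] for the standard facts used here.

**Proposition 7.** *The Brauer group of $X$ has an element of order two.*

*Proof.* For linear forms $a,b$ on $\Gamma$, put

$$(a\wedge b)(\gamma,\delta)=a(\gamma)b(\delta)+a(\delta)b(\gamma).$$

On the $j$-th factor $\mathbb P^1$, lifts of $\gamma$ and $\delta$ to $GL_2$ have commutator $(-1)^{\theta_j(\gamma,\delta)}$. The form $\theta_j$ is $\beta_1\wedge\beta_2$ for each $t_k$, and $\alpha_k\wedge\beta_k$ for $w_k$. These forms span

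$$S=\langle\,\beta_1\wedge\beta_2,\ \ \alpha_1\wedge\beta_1,\ \ \alpha_2\wedge\beta_2,\ \ \alpha_1\wedge\beta_2+\alpha_2\wedge\beta_1\,\rangle .$$

The form $\theta=\alpha_1\wedge\beta_2$ does not belong to $S$. On the other hand, every pair $(\gamma,\delta)$ satisfies the Plücker relation

$$(\alpha_1\wedge\alpha_2)(\beta_1\wedge\beta_2)+(\alpha_1\wedge\beta_1)(\alpha_2\wedge\beta_2)+(\alpha_1\wedge\beta_2)(\alpha_2\wedge\beta_1)=0 .$$

Therefore

$$\theta_j(\gamma,\delta)=0\text{ for all }j\quad\Longrightarrow\quad\theta(\gamma,\delta)=0.\tag{5}$$

Let $K$ be the function field of $(\mathbb P^1)^6$, so that $K^\Gamma=\mathbb C(X)$. The functions $\xi=w_1+w_1^{-1}$ and $\zeta=t_1+t_1^{-1}$ transform by the characters $(-1)^{\alpha_1}$ and $(-1)^{\beta_2}$. The quaternion class $\mathcal A=(\xi^2,\zeta^2)$ lies in $H^2(\Gamma,K^*)\subset\operatorname{Br}(K^\Gamma)$. It is represented by the cocycle

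$$c(\gamma,\delta)=(-1)^{\alpha_1(\gamma)\beta_2(\delta)}.$$

**The class is nonzero.** Suppose that $c(\gamma,\delta)=F_\gamma\cdot\gamma(F_\delta)/F_{\gamma\delta}$ with $F_\gamma\in K^*$. Then $\operatorname{div}F_\gamma$ is a 1-cocycle in the divisor group of $(\mathbb P^1)^6$. That group is a permutation module, so its $H^1$ vanishes. Hence $\operatorname{div}F_\gamma=\gamma D-D$ for some divisor $D$.

Let $s$ be a multihomogeneous rational function with divisor $D$, and let $(d_j)$ be its multidegree. Choose lifts $\tilde\gamma\in GL_2^6$. Each $F_\gamma$ is a constant multiple of $\tilde\gamma s/s$, so

$$(-1)^{\theta(\gamma,\delta)}=\frac{c(\gamma,\delta)}{c(\delta,\gamma)}=\frac{\tilde\gamma\tilde\delta s}{\tilde\delta\tilde\gamma s}=(-1)^{\sum_j d_j\theta_j(\gamma,\delta)} .$$

This contradicts $\theta\notin S$.

**The class is unramified.** Let $\nu$ be the valuation of a prime divisor of $X$, and let $\tilde\nu$ be a normalized valuation of $K$ above it. The inertia group is cyclic, so it has order at most two. If it is trivial, then $\nu(\xi^2)$ and $\nu(\zeta^2)$ are even, and the residue of $\mathcal A$ is trivial.

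Otherwise let $\iota$ generate the inertia group, and put

$$a=\tilde\nu(\xi)=\nu(\xi^2),\qquad b=\tilde\nu(\zeta)=\nu(\zeta^2).$$

The element $\iota$ acts trivially on the residue field and by $-1$ on $\mathfrak m/\mathfrak m^2$. Hence $a\equiv\alpha_1(\iota)$ and $b\equiv\beta_2(\iota)$ modulo 2.

The residue of $\mathcal A$ is the class of the reduction of $(\xi^b/\zeta^a)^2$, modulo squares in the residue field of $\nu$. An element $\delta$ of the decomposition group multiplies the unit $\xi^b/\zeta^a$ by $(-1)^{\theta(\iota,\delta)}$.

The centre of $\tilde\nu$ on $(\mathbb P^1)^6$ is irreducible, fixed pointwise by $\iota$, and preserved by $\delta$. On any factor where $\iota$ acts nontrivially, the centre therefore projects to a single point fixed by both elements. The Klein group has no fixed point on $\mathbb P^1$. So $\iota$ and $\delta$ generate a cyclic group on every factor, and all $\theta_j(\iota,\delta)$ vanish.

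By (5), $\theta(\iota,\delta)=0$. The reduction of $\xi^b/\zeta^a$ thus lies in the residue field of $\nu$, and the residue of $\mathcal A$ is trivial. By purity, $\mathcal A\in\operatorname{Br}(X)$. ∎

*Proof of Theorem A.* The sixfold $X$ is unirational, so $\operatorname{Br}(X)\cong H^3(X,\mathbb Z)_{\rm tors}$. This group is a stable birational invariant of smooth projective varieties, and it vanishes for projective space [AM]. By Proposition 7, $X$ is not stably rational. For $n>6$, take $X\times\mathbb P^{n-6}$ with the product metric. ∎

## 6. Proof of Theorem B

Here we change the level of a Kähler quotient. The notation of this section is independent of the preceding ones.

**Construction.** Put $c=n-1$, and let

$$(k_1,\dots,k_c)=\begin{cases}(3,4)&n=3,\\(1,2,3)&n=4,\\(1,\dots,1)&n\ge5.\end{cases}$$

Let $(\mathbb C^*)^2$, with character basis $h,H$, act on variables $x_0,\dots,x_n$ of weight $h$, a variable $y$ of weight $H$, and variables $z_j$ of weight $H-k_jh$. Consider the equations

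$$yx_i+\sum_{j=1}^cP_{ij}(x)z_j=0\qquad(i=1,\dots,c),\tag{6}$$

where $P_{ij}$ is a general form of degree $k_j+1$. Their zero set has two projective quotients:

- $Y$, the quotient of the locus where $x\neq0$ and $(y,z)\ne0$;
- $Z$, the quotient of the locus where $z\ne0$ and $(x,y)\ne0$.

On both loci the equations have independent differentials. Where $x\ne0$ and $z\ne0$, this follows from Bertini's theorem. Elsewhere $y\neq0$, and the differentials in $x$ are $y\,dx_i$.

Thus $Y$ is a smooth complete intersection of ample divisors of class $H+h$ in a $\mathbb P^c$-bundle over $\mathbb P^n$. By the Lefschetz theorem it is connected, with Picard group $\mathbb Zh\oplus\mathbb ZH$. The map $Y\to\mathbb P^n$ has nonempty linear fibres and $\dim Y=n$, so it is birational.

The varieties $Y$ and $Z$ agree outside $\{z=0\}\cong\mathbb P^1\subset Y$ and $\{x=0\}\cong\mathbb P(k_1,\dots,k_c)\subset Z$. Both loci have codimension at least two. Hence $Z$ is rational and has the same class group as $Y$. Adjunction gives

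$$K_Z=\Big(\sum k_j-2\Big)h-H .$$

Since the $k_j$ are pairwise coprime, $Z$ can be singular only at the coordinate points of $\{x=0\}$. There (6) eliminates $x_1,\dots,x_c$, and the singularity has type $\frac1{k_j}(1,1,(-k_i)_{i\ne j})$. Explicitly:

- for $n\ge5$, $Z$ is smooth;
- for $n=4$, the singularities are $\frac12(1,1,1,1)$ and $\frac13(1,1,2,1)$;
- for $n=3$, they are $\frac13(1,1,2)$ and $\frac14(1,1,1)$.

All except the last are terminal, by the Reid–Tai criterion [Re].

**Intersection numbers.** Products containing $H$ can be computed on $\{y=0\}$, so they agree on $Y$ and $Z$. The projective bundle formula gives $H^jh^{n-j}=s_j$ for $1\le j\le n$, where

$$\sum_j s_jt^j=\frac{(1+t)^c}{\prod_j(1-k_jt)} .$$

For $n=3,4,5$, the number $K_Z\cdot H^{n-1}$ equals, respectively,

$$5\cdot52-256=4,\qquad 4\cdot184-652=84,\qquad 2\cdot192-360=24 .$$

For $n\ge6$, the series $f=\big(\frac{1+t}{1-t}\big)^c$ has nondecreasing coefficients and satisfies $(1-t^2)f'=2cf$. Therefore

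$$ns_n=2(n-1)s_{n-1}+(n-2)s_{n-2}<3ns_{n-1},$$

and $K_Z\cdot H^{n-1}=(n-3)s_{n-1}-s_n>0$.

Put $D=H-k_1h$. The classes $H$ and $D$ bound the chamber that defines $Z$, so they are nef and $H+D$ is ample. Let $m_j=H^{n-j}D^j$. The Khovanskii–Teissier inequalities [La, §1.6] give $m_0m_{j+1}\le m_1m_j$. In the basis $H,D$, the class $K_Z$ has negative $D$-coefficient, so

$$K_Z\cdot H^{n-1-j}D^j\ge\frac{m_j}{m_0}\,K_Z\cdot H^{n-1}\geq 0.$$

It follows that

$$K_Z\cdot(aH+bD)^{n-1}>0\qquad\text{for all }a,b>0.\tag{7}$$

**Kähler classes on a resolution.** Let $\pi:X\to Z$ be a projective resolution that is an isomorphism over the smooth locus. For $n=3$, resolve $\frac14(1,1,1)$ by a single plane $E_0$, with normal bundle $\mathcal O(-4)$ and discrepancy $-\frac14$.

The manifold $X$ is rational, so its Kähler classes are real ample classes. By the negativity lemma [KM, Lemma 3.39], each has the form

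$$\kappa=\pi^*A-\sum\varepsilon_iE_i,\qquad A=aH+bD,\quad\varepsilon_i\ge0,$$

where the $E_i$ are the exceptional divisors. They map to points, so taking strict transforms shows that $A$ has positive degree on every curve of $Z$.

The class $H$ has degree zero on curves in $\{x=0\}$, where $y\neq0$. The class $D$ has degree zero on curves in $\{z_2=\dots=z_c=0\}$, where $z_1\ne0$. Both loci contain curves, so $a,b>0$.

Write $K_X=\pi^*K_Z+\sum a_iE_i$. Then

$$K_X\cdot\kappa^{n-1}=K_Z\cdot A^{n-1}+\sum a_i\,E_i\cdot\kappa^{n-1}.$$

For $n\ge4$ all $a_i$ are positive, so this number is positive by (7).

For $n=3$ we must bound the contribution of $E_0$. Here $(m_0,m_1,m_2)=(256,100,25)$. The divisors $z_1=0$ and $z_2=0$ are disjoint, so $D\cdot(4D-H)=0$ and $m_3=25/4$. Since $K_Z=(2H-5D)/3$,

$$K_Z\cdot A^2=4a^2+50ab+\tfrac{25}4b^2 .$$

The curve $\{x=0\}=\mathbb P(3,4)$ has $A$-degree $b/4$, and its strict transform meets $E_0$. So $\varepsilon_0<b/4$, and $E_0\cdot\kappa^2=16\varepsilon_0^2<b^2$. Hence

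$$K_X\cdot\kappa^2\ge4a^2+50ab+6b^2>0 .$$

The total scalar curvature of a Kähler metric in the class $\kappa$ is a positive multiple of $-K_X\cdot\kappa^{n-1}$, so it is negative. By Berger's formula, the scalar curvature at a point is a positive multiple of the average holomorphic sectional curvature there. Thus HSC ≥ 0 is impossible. ∎
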